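# Pink's conjecture on generalised Hecke orbits for mixed Shimura varieties of abelian type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Pink's conjecture on generalised Hecke orbits, over $\mathbb C$, for every mixed Shimura variety whose pure part is of abelian type, with no restriction on the toric part. Following Aslanyan and Daw, we combine the geometric Zilber–Pink theorem with a Mordell–Lang statement on a quotient. The arithmetic input is a new height bound for families of torus torsors over abelian varieties. It also gives a finiteness theorem for integral points on subvarieties of such torsors.

## 1. Introduction

Pink conjectured [P2, Conj. 1.6] that an irreducible subvariety of a mixed Shimura variety which meets a generalised Hecke orbit in a Zariski dense set is weakly special.

We use connected mixed Shimura data $(P,X)$ and varieties $S=\Gamma\backslash X$ as in [P2]. Let $P^u$ be the unipotent radical, $U\subset P^u$ its weight $-2$ part, $V=P^u/U$ and $G=P/P^u$. At a suitable level, $S$ is a torsor under a torus of dimension $\dim U$, over an abelian scheme, over a pure Shimura variety $S_G$.

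We say that $S$ is of *abelian type* if $(G,X_G)$ has the same adjoint datum as a datum of Hodge type. This property passes to products, subdata and quotients.

Let $x_0$ be a point of any mixed datum of abelian type, with Mumford–Tate group $M$. Following [RY1], let $\Sigma(x_0)\subset S$ be the image of
$$X\cap\{\varphi\circ x_0:\varphi\in\operatorname{Hom}_{\mathbb Q}(M,P)\}.$$
For $x_0\in X$ this contains Pink's generalised Hecke orbit of $[x_0]$.

**Theorem A.** *Let $S$ be a mixed Shimura variety of abelian type and $Z\subset S_{\mathbb C}$ an irreducible closed subvariety. If $Z\cap\Sigma(x_0)$ is Zariski dense in $Z$, then $Z$ is weakly special.*

### Previous results

- Inside one semiabelian variety, this is the Mordell–Lang theorem of Faltings, Vojta, Hindry and McQuillan (see [Fa, Vo, McQ]).
- For special $x_0$, it is a case of the mixed André–Oort theorem, due to Gao [G1] together with Tsimerman's Galois bounds.
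- Richard and Yafaev [RY2] proved it for pure varieties of abelian type, after Orr [Or] had treated curves in Siegel varieties.
- For universal abelian schemes, cases are due to Gao [G2], Dill [D1, D2] and Richard–Yafaev [RY3]. The December 2026 preprint [X1] announces Pink's conjecture, and the stronger hybrid conjecture, for the universal abelian scheme.

Pure varieties and universal abelian schemes have $U=0$. We claim no priority in that case, and we do not use [X1].

**The new content of Theorem A is that $U$ is arbitrary.** It covers universal semiabelian schemes, Poincaré biextensions and moduli of 1-motives. To our knowledge it is new even inside the Poincaré biextension of one abelian variety. We do not treat hybrid orbits, or pure parts that are not of abelian type.

### The height bound

Write $\int\cdot\,dv$ for the usual normalised sum over the places of a sufficiently large number field. Line bundles are written additively.

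Let $B$ be a quasi-projective variety over $\overline{\mathbb Q}$, with the Weil height $h_B$ of a projective embedding. Let $\mathcal A\to B$ be a projective abelian scheme with symmetric rigidified line bundles $L_1,\dots,L_t$. Let $\pi:\mathcal E\to\mathcal A$ be the associated $\mathbb G_m^t$-torsor, with fibres $E_b\to A_b$.

A point $x\in E_b$ is a tuple of nonzero vectors $z_j(x)\in L_j|_{\pi x}$. Using canonical metrics, put
$$\ell_v(x)=(\log\|z_j(x)\|_v)_j\in\mathbb R^t.$$
Put $L_e=\sum e_jL_j$. Fix a symmetric rigidified $\Theta$ such that $\Theta-L_e$ is relatively very ample for all $e\in\{-1,0,1\}^t$, and set
$$\hat h(x)=\hat h_\Theta(\pi x)+\int|\ell_v(x)|_1\,dv.$$

A set $\Sigma\subset\mathcal E(\overline{\mathbb Q})$ has *finite rank* if:

1. the $A_b$ with $\Sigma\cap E_b\neq\emptyset$ lie in finitely many isogeny classes;
2. there are an abelian variety $A_0$ and $p_0\in A_0(\overline{\mathbb Q})$ such that, for each $x\in\Sigma\cap E_b$, a positive multiple of $\pi x$ lies in $\operatorname{Hom}(A_0,A_b)p_0$;
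3. the functions $v\mapsto\ell_v(x)$, for $x\in\Sigma$, span a finite-dimensional real vector space.

For a variety $Y$, let $\operatorname{Sp}(Y)$ be the Zariski closure of the union of the images of all nonconstant morphisms to $Y$ from $\mathbb G_m$ or from abelian varieties.

**Theorem B.** *Let $Z\subset\mathcal E$ be closed and let $\Sigma$ have finite rank. There is a constant $c$ such that*
$$\hat h(x)\le c\,(1+h_B(b))\qquad\text{for all } b \text{ and all } x\in\Sigma\cap Z_b\smallsetminus\operatorname{Sp}(Z_b).$$

**Corollary C.** *(a) Let $Z$ be a closed subvariety of a $\mathbb G_m^t$-torsor over an abelian variety over a number field. On any model of $Z$, only finitely many rational points that are integral outside a given finite set of places lie outside $\operatorname{Sp}(Z)$.*

*(b) On an elliptic curve over $\mathbb Q$ in Weierstrass form, there are only finitely many pairs of rational points $P\neq\pm Q$ whose $x$-coordinates have the same denominator.*

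When the torsor is a group, (a) is due to Vojta [Vo]. Statement (b) is recorded in [X2] as a consequence of Vojta's conjecture.

### Method

Aslanyan and Daw [AD] place atypical subvarieties in the fibres of finitely many quotient maps, and apply Mordell–Lang in the quotients. In §6 we use this idea twice: for an induction on dimension, and to pass from $\overline{\mathbb Q}$ to $\mathbb C$. Section 5 uses the Pila–Zannier strategy.

Theorem B is proved in §§2–4 by the Vojta–Faltings method. The idea of comparing points in different isogenous fibres is Dill's [D2], and the use of arithmetic bigness in place of Siegel's lemma follows Yuan. Since $E_b$ is in general not a group, there is no difference map with which to build Vojta's divisor. We replace it by a thin polytope, and obtain positivity from the divisors along which a subvariety degenerates.

## 2. A minimal counterexample to Theorem B

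### Bundles attached to polytopes

Let $E\to A$ be a torsor as above over one abelian variety. The bundle $\pi^*L_e$ has a tautological nowhere vanishing section $z^e$.

For a rational polytope $\Pi\subset\mathbb R^t$, put $\phi_\Pi(\ell)=\max_{e\in\Pi}\langle e,\ell\rangle$. Compactify the fibres of $E$ using a projective fan that refines the normal fans of the polytopes under consideration. For a symmetric $\mathbb Q$-line bundle $\Lambda$ on $A$, let $[\Lambda,\Pi]$ be $\pi^*\Lambda$ plus the toric boundary divisor of $\Pi$. On $E$, give it the canonical metric of $\Lambda$ multiplied by $\exp(-\phi_\Pi(\ell_v))$. Its height is
$$h_{[\Lambda,\Pi]}(x)=\hat h_\Lambda(\pi x)+\int\phi_\Pi(\ell_v(x))\,dv.$$
For integral $e\in k\Pi$ and $\theta\in H^0(A,k\Lambda-L_e)$, the product $z^e\theta$ is a global section of $k[\Lambda,\Pi]$.

We use three facts.

**(F1)** If $\Lambda$ is ample, there are $k_0$ and constants $c_v$, almost all zero, with this property: for each $k=4^jk_0$, there are finitely many sections $\tau$ of $k\Lambda$ with $|\log\max_\tau\|\tau\|_v|\le c_v$ everywhere. Indeed, pull back generating sections of $k_0\Lambda$ by $[2^j]$. Any sufficiently divisible $k_0$ works.

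**(F2)** Call $[\Lambda,\Pi]$ *positive* if $\Lambda-L_e$ is ample at every vertex $e$ of $\Pi$. A positive bundle is a nef adelic bundle. Indeed, (F1) at the vertices makes its metric a uniform limit of roots of maximum metrics attached to generating sections $z^{ke}\tau$.

**(F3)** If $\Lambda'-\Lambda$ is nef and $\Pi\subset\Pi'$, then $[\Lambda',\Pi']-[\Lambda,\Pi]$ is the sum of a nef adelic bundle and an effective adelic divisor supported on the boundary. So, on the closure of a subvariety of $E$, geometric and arithmetic intersection numbers of nef bundles of this form are monotone in $(\Lambda,\Pi)$.

### Coordinates

After stratifying $B$, assume it is affine. Choose finitely many sections $\theta_{e,\mu}$ of $\Theta-L_e$ embedding each $A_b$, for each $e\in\{-1,0,1\}^t$. Tate's telescoping argument in families (Silverman–Tate) gives $\delta_v(b)\ge0$ with
$$\Big|\log\max_\mu\|\theta_{e,\mu}\|_v\Big|\le\delta_v(b)\ \text{ on }A_b(\mathbb C_v),\qquad\int\delta_v(b)\,dv\ll1+h_B(b).\tag{1}$$
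We take $\delta_v\ge1$ at infinite places.

The sections $X_{e,\mu}=z^e\theta_{e,\mu}$ embed $E_b$ as a closed subvariety of $\mathbb P^N\smallsetminus\{X_{0,\mu}=0\ \forall\mu\}$. The pullback of $\mathcal O(1)$ is the positive bundle $[\Theta,[-1,1]^t]$, whose height is $\hat h$. Its metric differs from the maximum metric by a factor at most $e^{\delta_v(b)}$. Degrees and heights of subvarieties of $E_b$ refer to their closures in $\mathbb P^N$.

### The sequence

Suppose Theorem B fails. Then there are $x_n\in\Sigma\cap Z_{b_n}\smallsetminus\operatorname{Sp}(Z_{b_n})$ with
$$1+h_B(b_n)=o(h_n),\qquad h_n:=\hat h(x_n).$$
Consider, along subsequences, irreducible closed $Y_n\subset Z_{b_n}$ containing $x_n$, of bounded degree and height $o(h_n)$. Components of $Z_{b_n}$ qualify. Choose such a sequence of minimal constant dimension $d$; this is a sequential form of Faltings's induction.

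We have $d\ge1$ and $\operatorname{Sp}(Y_n)\ne Y_n$. Minimality and the arithmetic Bézout theorem give:

**(G)** Along any subsequence, forms of bounded degree and height $o(h_n)$ that do not vanish on $Y_n$ do not vanish at $x_n$ for large $n$.

Choose linear forms $T_0,\dots,T_d$, with bounded integer coefficients, that define a finite map $\overline{Y_n}\to\mathbb P^d$. Put $s_j=T_j/T_0$. Each nonzero function $\xi=X_{e,\mu}/T_0$ on $Y_n$ has a monic minimal polynomial $R(s,\xi)$ of bounded degree and height $o(h_n)$.

By (G), none of $T_0$, $\xi$, $\partial_\xi R$ vanishes at $x_n$ for large $n$. Hence $x_n$ is a smooth point of $Y_n$, with local coordinates $s-s(x_n)$.

**Lemma 2.1.** *There are radii $r_{n,v}\le1$, almost all equal to $1$, with $\int\log r_{n,v}^{-1}\,dv\ll h_n$ and the following property. The local inverse of $s$ extends to the open polydisc of radius $r_{n,v}$ and maps it into $Y_n$. On this polydisc, $\ell_v$ and the logarithm of the canonical norm of $T_0\in H^0(\pi^*\Theta)$ vary by $O(\delta_v(b_n))$.*

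*Proof.* Substitute $s=s(x_n)+s'$ and $\xi=\xi(x_n)(1+w)$. The equation $R=0$ becomes
$$w=\sum_{\alpha\ne0\text{ or }j\ge2}c_{\alpha j}s'^\alpha w^j,$$
with boundedly many coefficients, each of height $O(h_n)$.

Let $\gamma_v$ be the maximum of $1$ and all the $|c_{\alpha j}|_v$, for all $\xi$, multiplied by a large constant at infinite places. For $|s'|<r_{n,v}:=\gamma_v^{-2}$, iteration converges to a solution with $|w|<\gamma_v^{-1}$. So every $|\xi|_v$ is constant on the polydisc at finite places, and varies by a bounded factor at infinite places. The assertions follow from (1). ∎

## 3. A Vojta inequality

Pass to a subsequence with $h_{n+1}/h_n\to\infty$. Choose rational $\rho_n>0$ such that $a_n=\rho_n^2$ satisfies $a_nh_n\to1$.

Fix $m\ge2$ and relabel the indices $n+1,\dots,n+m$ as $1,\dots,m$. All limits are taken as $n\to\infty$. Put $Y=\prod Y_i$ and $x=(x_i)$. On the product torsor, put
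$$\Theta_a=\sum a_i\Theta_i,\qquad\square=\prod[-a_i,a_i]^t,\qquad\mathcal N=[\Theta_a,\square].$$
Thus $h_{\mathcal N}(x)\to m$. Intersection numbers are taken on the closure of $Y$, and bars denote arithmetic intersections.

**Proposition 3.1.** *Fix rational numbers $c>\eta>0$. Suppose that for each large $n$ we have a positive bundle $\mathcal M=[\Lambda,\Pi]$ with $c\Theta_a-\Lambda$ ample, $\Pi\subset c\,\square$, and*
$$\mathcal M^{md}\ge c^{-1}\prod a_i^d,\qquad\mathcal M^{md}\ge2md\,\eta\,\mathcal M^{md-1}\mathcal N.$$
*Then $\liminf h_{\mathcal M}(x)\ge m\eta$.*

*Proof.* **Step 1: a small section.** Expanding on the product gives
$$\overline{\mathcal N}^{md+1}\ll\prod a_i^d\cdot\sum a_i\big(h(Y_i)+1+h_B(b_i)\big)=o\Big(\prod a_i^d\Big).$$
By (F3), $\overline{\mathcal M}^{md}\overline{\mathcal N}$ is also $o(\prod a_i^d)$.

Yuan's theorem ([Yu, Thm. 2.2], in adelic form [YZ, Thm. 5.2.2]) says the following. If $\bar L,\bar L'$ are nef adelic bundles on a projective variety of dimension $j$, and $\bar L^{j+1}-(j+1)\bar L^j\bar L'>0$, then some multiple of $\bar L-\bar L'$ has a nonzero section of norm at most $1$ at all places.

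Take $\bar L'=\eta\overline{\mathcal N}$, and let $\bar L$ be $\overline{\mathcal M}$ with archimedean norms multiplied by $e^{-\kappa}$. The quantity in Yuan's theorem is at least
$$(md+1)\Big(\tfrac\kappa2\mathcal M^{md}-\eta\,\overline{\mathcal M}^{md}\overline{\mathcal N}\Big),$$
which is positive for a suitable $\kappa=o(1)$.

We obtain $k$ and a nonzero section $\sigma$ of $k\pi^*(\Lambda-\eta\Theta_a)$ on $Y$ whose canonical norm satisfies
$$\log\|\sigma\|_v\le k(\phi_\Pi-\eta\phi_\square)(\ell_v)+\mathsf e_v.\tag{2}$$
Here and below, $\mathsf e_v\ge0$ denotes a quantity independent of the point, with $\int\mathsf e_v\,dv=o(k)$.

Replace $\sigma$ by a suitable high power. Then (F1) gives finitely many sections $\tau$ of $k(c\Theta_a-\Lambda)$ with
$$\big|\log\max_\tau\|\tau\|_v\big|\le\mathsf e_v.\tag{3}$$
Put $k_i=k(c-\eta)a_i$. Each $\sigma\tau$ is a section of $\mathcal O(k_1,\dots,k_m)$ on $Y$. By (1)–(3) and $\phi_\Pi\le c\phi_\square$, its logarithmic norm for the maximum metric is at most $\mathsf e_v$.

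**Step 2: the index tends to zero.** The index of $\sigma$ at $x$ is the minimum of $\sum|\alpha_i|/k_i$ over its nonzero Taylor coefficients in the local coordinates chosen above.

Choose $\tau$ with $\tau(\pi x)\neq0$. Let $F$ be the norm of $\sigma\tau$ under the finite map $p:\prod\overline{Y_i}\to(\mathbb P^d)^m$. It is a bounded rational section, hence a polynomial, of multidegree $(k_i\deg p)_i$.

The monic equations $R$ compare the maximum metrics on the two sides of $p$, with total error $\mathsf e_v$. Cauchy's inequalities then give $h(F)=o(k)$. The quotient $p^*F/(\sigma\tau)$ is a product of conjugates of $\sigma\tau$, so it is bounded, and hence regular at the smooth point $x$. Therefore $F$ has index at $p(x)$ at least that of $\sigma$ at $x$.

We use Faltings's product theorem [Fa] in the form of [Ev, Corollary]. Given $m,d$ and $\iota>0$, there is $c'$ with the following property. Suppose a nonzero form $F$ on $(\mathbb P^d)^m$ has multidegree $(d_i)$ with $d_i/d_{i+1}\ge c'$, and has index at least $\iota$ at a point for the weights $d_i$. Then the point lies in a proper product subvariety $\prod Z_i$ with
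$$\deg Z_i\le c',\qquad\sum d_ih(Z_i)\le c'\Big(h(F)+\sum d_i\Big).$$

In our case $\deg p$ is bounded, $k_i\asymp k/h_i$, and the right side is $o(k)$. If the index stayed above some $\iota>0$ along a subsequence, then for some fixed $i$ the projection of $x_i$ would infinitely often lie on a hypersurface of bounded degree and height $o(h_i)$. This contradicts (G).

So a multi-index $\alpha$ realising the index satisfies $\sum|\alpha_i|h_i=o(k)$.

**Step 3: the product formula.** By minimality of $\alpha$, the Taylor coefficient $\sigma_\alpha$ is a well-defined nonzero vector in the fibre of $k(\Lambda-\eta\Theta_a)$ at $\pi x$. The corresponding coefficient of the function $\sigma\tau/\prod_iT_{0,i}^{k_i}$ is
$$\sigma_\alpha\,\tau(\pi x)\Big/\prod_iT_{0,i}(x_i)^{k_i}.$$
Apply Cauchy's inequality on the product of the polydiscs of Lemma 2.1, and take the maximum over $\tau$. By (2) and (3),
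$$\log\|\sigma_\alpha\|_v\le k(\phi_\Pi-\eta\phi_\square)(\ell_v(x))+\sum_i|\alpha_i|\log r_{i,v}^{-1}+\mathsf e_v.$$
The left side integrates to $-k\hat h_{\Lambda-\eta\Theta_a}(\pi x)$, and the last two terms integrate to $o(k)$. Hence $h_{\mathcal M}(x)\ge\eta h_{\mathcal N}(x)-o(1)$. ∎

## 4. Construction of the bundle

### 4.1. Degeneration

Let $\mathbb K=\mathbb C((\varpi^{\mathbb R}))$ be the algebraically closed field of Hahn series. An *arc* of a subvariety $Y\subset E$ is a point $y\in Y(\mathbb K)$.

Its *centre* is the $\overline{\mathbb Q}$-Zariski closure in $A$ of the reduction of $\pi y$. Define $\nu_y:\mathbb Z^t\to\mathbb R$ by $\nu_y(e)=\operatorname{val}z^e(y)$, using local frames at the generic point of the centre. The *rank* of $y$ is the rank of the image of $\nu_y$.

**Lemma 4.1.** *Let $Y\subset E$ be irreducible and closed, with $\operatorname{Sp}(Y)\ne Y$. Put $W=\overline{\pi Y}$, $r=\dim Y-\dim W$ and $H=\operatorname{Stab}(W)^\circ$.*

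*(a) There are linearly independent $\chi_1,\dots,\chi_t\in\mathbb Z^t$ and, for each $j$, an arc $y$ of $Y$ with centre $W$, rank at least $r$, and $\nu_y(\chi_j)=0$.*

*(b) There is a reduced divisor $D\subset W$, possibly empty, such that $H\cap\operatorname{Stab}(D)$ is finite and each component of $D$ is the centre of an arc of $Y$ of rank at least $r+1$.*

*For $Y$ of bounded degree in the fibres of $\mathcal E$, the $\chi_j$ and the degrees of $W$ and $D$ can be taken bounded.*

*Proof.* Trivialise the $L_j$ generically on $W$. Renumber so that $z_1,\dots,z_r$ is a transcendence basis of $\overline{\mathbb Q}(Y)$ over $\overline{\mathbb Q}(W)$. For $j>r$, let
$$f_j=\sum_\chi\theta_{j,\chi}z^\chi$$
be the irreducible relation between $z_1,\dots,z_r,z_j$. Intrinsically, $\theta_{j,\chi}$ is a rational section of $-L_\chi$ on $W$. By dimension, the generic fibre of $Y\to W$ is a component of the common zero set of the $f_j$.

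The edge vectors of the Newton polytopes of the $f_j$ span $\mathbb Q^t$. Otherwise a one-parameter subgroup would preserve this zero set, hence $Y$, and we would have $\operatorname{Sp}(Y)=Y$.

Embed $\overline{\mathbb Q}(W)$ in $\mathbb K$ so as to induce either the trivial valuation, or the valuation of a prime divisor $D'$ of the normalisation of $W$. Consider an edge, lying over $[\chi,\chi']$, of the lower convex hull of the points $(\chi,\operatorname{val}\theta_{j,\chi})$.

We use Kapranov's theorem and the compatibility of tropicalisation with monomial maps [MS, Thms. 3.1.3, 3.2.3, Cor. 3.2.13]. They show that the valuation vectors of $(z_1,\dots,z_r,z_j)$, at arcs over our embedding, contain a nonempty open subset of the hyperplane
$$\langle\nu,\chi-\chi'\rangle=\operatorname{val}\theta_{j,\chi'}-\operatorname{val}\theta_{j,\chi}$$
in $\mathbb R^{r+1}$. A very general point of this hyperplane has rank $r$ if the right side is zero, and rank $r+1$ otherwise. The trivial valuation now gives (a).

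Call $D'$ *critical* if some $\theta_{j,\chi}/\theta_{j,\chi'}$, with $\chi'$ a vertex of the Newton polytope of $f_j$, has a pole along $D'$. In that case the lower hull has a non-horizontal edge, which gives an arc of rank at least $r+1$. Let $D$ be the union of the images in $W$ of the critical divisors.

Suppose a nonzero abelian subvariety $H'\subset H$ stabilises $D$. It then stabilises $W^\circ=W^{\rm sm}\smallsetminus D$, where all the above ratios are regular. For two vertices $\chi,\chi'$ of one Newton polytope, the ratio trivialises $L_{\chi'-\chi}$ on $W^\circ$. Since these differences span $\mathbb Q^t$, every $L_j$ is torsion on every $H'$-coset in $W^\circ$.

Thus each point of $E|_{W^\circ}$ lies on the image of an abelian variety mapping onto an $H'$-coset. After division by a vertex term, each $f_j$ is a regular function on $E|_{W^\circ}$, so it is constant on these complete subvarieties. The one through a general point of $Y$ therefore lies in $Y$. This gives $\operatorname{Sp}(Y)=Y$, a contradiction, and proves (b).

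Subvarieties of bounded degree lie in finitely many algebraic families. The $f_j$, the zeros and poles of their coefficients, and the singular locus of $W$ spread out over each family. Noetherian induction gives the last assertion. ∎

### 4.2. Tangent spaces

Fix $\overline{\mathbb Q}\subset\mathbb C$, and let $g=\dim A$. The polarisation $\Theta$ gives a Hermitian norm on $\operatorname{Lie}A$ and a Kähler form $\omega$. For a reduced $C\subset A$ of pure dimension $j$, put
$$Q_C(\zeta)=\int_{C^{\rm sm}}\operatorname{dist}(\zeta,T_yC)^2\,\frac{\omega^j}{j!}.$$
The kernel of this Hermitian form is $\operatorname{Lie}\operatorname{Stab}(C)$.

**Lemma 4.2.** *For $W,H,D$ as in Lemma 4.1, with constants depending only on $g$ and the degrees,*
$$Q_W(\zeta)\gg\operatorname{dist}(\zeta,\operatorname{Lie}H)^2\ \text{ for all }\zeta,\qquad Q_D(\zeta)\gg|\zeta|^2\ \text{ for }\zeta\in\operatorname{Lie}H.$$

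*Proof.* As an operator, $Q_C=\operatorname{vol}(C)-P_C$, where $P_C$ is the integral of the orthogonal projections onto the $T_yC$. (This is essentially the Matsusaka–Morikawa endomorphism.) For $j\ge1$ and real linear forms $\xi,\xi'$ that are integral on the period lattice,
$$(j-1)!\,\omega^{-1}(\xi\circ P_C,\xi')=\pm\int_C d\xi\wedge d\xi'\wedge\omega^{j-1}\in\mathbb Z.$$
Since $\omega$ is integral, $g!\,Q_C$ preserves the lattice. This is clear also for $j=0$.

So, for each of $g!\,Q_W$ and $g!(Q_W+Q_D)$, the product of the nonzero eigenvalues is a positive integer. The eigenvalues are bounded above, so the nonzero ones are bounded below. The two kernels are $\operatorname{Lie}H$ and $0$. ∎

### 4.3. Comparing the fibres

Apply Lemma 4.1 to each $Y_n$. On a subsequence, the $\chi_j$, $\dim W_n$ and $g'=\dim H_n$ are constant. We may also assume that $H_n$ and its orthogonal complement in $A_n=A_{b_n}$ are isogenous to fixed $H_*$ and $H_*'$. Give $A_*=H_*\times H_*'$ a symmetric product polarisation $\Theta_*$.

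For an isogeny $\psi$ of polarised abelian varieties, $(\psi\psi^\dagger)^{-1/2}\psi$ is an isometry in $\operatorname{Hom}\otimes\mathbb R$. Approximating on the two factors, we get $\psi_n\in\operatorname{Hom}(A_n,A_*)\otimes\mathbb Q$ with
$$\psi_n(H_n)=H_*,\qquad\tfrac12|w|^2\le|\psi_nw|^2\le2|w|^2.$$

The following sequences are bounded and lie in fixed finite-dimensional spaces:

- the points $\rho_n\psi_n(\pi x_n)$, for the Néron–Tate norm;
- the functions $v\mapsto a_n\ell_v(x_n)$, for the $L^1$ norm;
- the Hermitian forms of the $L_j|_{A_n}$, transported to $\operatorname{Lie}A_*$ by $\psi_n$.

For the first two we use that $\Sigma$ has finite rank; for the third, that $\Theta\pm L_j$ is ample. Pass to a subsequence on which all three converge.

Take $m=g+t+2$ and use the notation of §3. On $\prod A_i$, define the nef class
$$\Delta=\sum_{i<j}(\rho_i\psi_i\operatorname{pr}_i-\rho_j\psi_j\operatorname{pr}_j)^*\Theta_*.$$
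Put $q=m\dim W_i-g'$. The difference maps kill a $g'$-dimensional abelian subvariety of $\prod H_i$. So on $\prod W_i$, the class $\Delta$ is pulled back from a variety of dimension at most $q$.

**Lemma 4.3.** *Put $C_i=W_i$ for $i>g'$. One can choose components $C_i$ of $D_i$ for $i\le g'$ so that $C=\prod C_i$, which has dimension $q$, satisfies*
$$\Delta^q\cdot C\gg\prod a_i^{\dim C_i}.$$

*Proof.* The $D_i$ have boundedly many components, so it suffices to prove the bound with $C_i=D_i$ for $i\le g'$.

The Hermitian form of $\Delta$ at a tangent vector $(w_i)$ is at least $\min_\zeta\sum|\rho_iw_i-\psi_i^{-1}\zeta|^2$. We integrate its determinant on $\bigoplus T_{y_i}C_i$ over $C$. Removing the $\rho_i$ extracts the factor $\prod a_i^{\dim C_i}$.

Take Schur complements in both orders in the form $\sum|w_i-\psi_i^{-1}\zeta|^2$ in the variables $(w,\zeta)$. This shows that the remaining determinant equals
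$$\frac{\det\big(\sum_i\operatorname{dist}(\psi_i^{-1}\zeta,T_{y_i}C_i)^2\big)}{\det\big(\sum_i|\psi_i^{-1}\zeta|^2\big)},$$
where both determinants are of forms in $\zeta\in\operatorname{Lie}A_*$.

The denominator is bounded. The numerator is at least the mixed discriminant of its first $g$ summands. By multilinearity, the integral is $\gg$ the mixed discriminant of the forms $Q_{C_i}\circ\psi_i^{-1}$, $1\le i\le g$.

By Lemma 4.2, the last $g-g'$ of these forms are $\gg\operatorname{dist}(\zeta,\operatorname{Lie}H_*)^2$. By monotonicity we may replace them by this form. The mixed discriminant then becomes a constant times that of the first $g'$ forms restricted to $\operatorname{Lie}H_*$. This is $\gg1$, again by Lemma 4.2. ∎

### 4.4. Proof of Theorem B

Let $\epsilon>0$ be a small rational number. In this subsection, implied constants are independent of $\epsilon$ and $n$, and $n$ is large in terms of $\epsilon$. Define
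$$\Pi=\Big\{(a_ie_i)_i:\ e_i\in\mathbb R^t,\ |e_i|_\infty\le\epsilon,\ \Big|\sum e_i\Big|_\infty\le\epsilon^2\Big\},$$
$$\Lambda=\Delta+c_1\epsilon^2\Theta_a,\qquad\mathcal M=[\Lambda,\Pi].$$

**Positivity.** Let $e\in\Pi$, and put $\zeta_i=\rho_i\psi_iw_i$. The transported Hermitian forms of the $L_j$ converge, so the form of $L_e$ at $(w_i)$ has absolute value
$$\ll\epsilon^2\sum|\zeta_i|^2+\epsilon\sum|\zeta_i-\zeta_1|\,|\zeta_i+\zeta_1|.$$
The form of $\Delta$ is $\sum_{i<j}|\zeta_i-\zeta_j|^2$. By the arithmetic–geometric mean inequality, we can fix $c_1$, independent of $\epsilon$, such that
$$\Lambda-L_e-\tfrac12\Delta-2\epsilon^2\Theta_a\quad\text{is ample for all }e\in\Pi.\tag{4}$$
In particular $\mathcal M$ is positive.

**Lower bound.** We claim that
$$\mathcal M^{md}\gg\epsilon^{md-q}\prod a_i^d.\tag{5}$$

By Lemma 4.1, choose arcs $y_i$ of $Y_i$ with centre $C_i$ and rank at least $r_i:=d-\dim C_i$, such that $\nu_{y_{g+j}}(\chi_j)=0$ for $1\le j\le t$. (If $t=0$, take generic points.)

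Applying automorphisms of $\mathbb C/\overline{\mathbb Q}$ to the coefficients, we may assume that $y=(y_i)$ has centre $C$. Rescaling exponents, we may assume that the images of the $\nu_{y_i}$ span independent $\mathbb Q$-subspaces of $\mathbb R$.

Choose sets $I_i$ of $r_i$ coordinates with $\nu_{y_i}$ injective on $\mathbb Z^{I_i}$. Let $k$ be large and divisible. Take any $e_i\in\mathbb Z^{I_i}$ with $|e_i|_\infty\le c_2k\epsilon a_i$, where $c_2>0$ is a small constant. Write $\sum e_i/a_i=\sum\lambda_j\chi_j$, and replace each $e_{g+j}$ by
$$e_{g+j}-\lfloor a_{g+j}\lambda_j\rfloor\chi_j.$$
This leaves $\nu_y(e)$ unchanged and puts $e$ in $k\Pi$. We obtain $\gg\prod(k\epsilon a_i)^{r_i}$ lattice points of $k\Pi$ with distinct values $\nu_y(e)$.

Put $\Lambda'=\frac12\Delta+\epsilon^2\Theta_a$. By (4), $k\Lambda-L_e-k\Lambda'$ is a sum of two ample bundles on an abelian variety, so it is globally generated. Multiply $H^0(k\Lambda')$ by one of its sections that does not vanish identically on $C$. This shows that $H^0(k\Lambda-L_e)$ has a subspace $F_e$ which restricts injectively to $C$, with
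$$\dim F_e\gg k^q\,\Lambda'^{\,q}\cdot C\gg k^q\prod a_i^{\dim C_i}.$$
The last inequality is Lemma 4.3.

Every nonzero element of $z^eF_e$ has valuation exactly $\nu_y(e)$ at $y$. So the direct sum of the $z^eF_e$ injects into the sections of $k\mathcal M$ on the closure of $Y$. Since $\mathcal M$ is nef and $\sum r_i=md-q$, asymptotic Riemann–Roch gives (5).

**Upper bound.** Suppose $c_1\epsilon\le1$. In the order of (F3), $\mathcal M\le\Delta+\epsilon\mathcal N$ and $\Delta\ll\mathcal N$. Intersection numbers involving $\Delta^{q+1}$ vanish. Hence
$$\mathcal M^{md-1}\mathcal N\ll\epsilon^{md-q-1}\prod a_i^d.\tag{6}$$

**Conclusion.** By (5) and (6), Proposition 3.1 applies with $\eta=c_3\epsilon$, where $c_3>0$ is independent of $\epsilon$. (The constant $c$ in that proposition may depend on $\epsilon$.) Thus
$$\liminf h_{\mathcal M}(x)\ge mc_3\epsilon.$$

On the other hand, $\hat h_\Delta(\pi x)\to0$, because the points $\rho_n\psi_n(\pi x_n)$ converge. Also
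$$\phi_\Pi(\ell_v(x))\le\epsilon^2|a_1\ell_v(x_1)|_1+\epsilon\sum_i|a_i\ell_v(x_i)-a_1\ell_v(x_1)|_1,$$
and the right side integrates to at most $\epsilon^2+o(1)$. So
$$\limsup h_{\mathcal M}(x)\le(mc_1+1)\epsilon^2.$$
For small $\epsilon$ this is a contradiction. ∎

### 4.5. Proof of Corollary C

(a) After a finite field extension, each line bundle defining the torsor is the sum of a symmetric bundle and an element of $\operatorname{Pic}^0$. Using Poincaré bundles, the torsor is therefore a closed subvariety of a torsor over $A\times(A^\vee)^t$ defined by symmetric bundles.

For integral points, $\ell_v$ vanishes outside a fixed finite set of places. Together with the Mordell–Weil theorem, this shows that they form a set of finite rank. Apply Theorem B with $B$ a point, and then Northcott's theorem.

(b) Let $A$ be the curve and $s$ the canonical section of $\mathcal O([0])$. In the torsor of $\operatorname{pr}_1^*\mathcal O([0])-\operatorname{pr}_2^*\mathcal O([0])$ over $A^2$, take
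$$Z=\{z\,s(Q)=s(P)\}.$$
Pairs with equal denominators give points of $Z$ with $\ell_p=0$ outside a fixed finite set of primes. As in (a), all but finitely many lie in $\operatorname{Sp}(Z)$.

The only positive-dimensional fibre of $Z\to A^2$ is over the origin. A positive-dimensional coset in $\pi(Z)$ meets the two axes only at the origin, so it is the graph of an automorphism of $A$. Automorphisms other than $\pm1$ are not defined over $\mathbb Q$, so their graphs have finitely many rational points. ∎

## 5. Algebraic orbits

Let $S_0$ be a mixed Shimura variety attached to $M=\operatorname{MT}(x_0)$, and put $s_0=[x_0]\in S_0$. Each $\varphi$ in the definition of $\Sigma(x_0)$ is a morphism of Shimura data. Mixed Shimura varieties and their morphisms are defined over $\overline{\mathbb Q}$ [P1]. Call $x_0$ *algebraic* if $s_0\in S_0(\overline{\mathbb Q})$.

For closed $Z\subset S$, let $Z^{\rm ws}$ be the Zariski closure of the union of the positive-dimensional weakly special subvarieties contained in $Z$. If $Z$ is defined over $\overline{\mathbb Q}$, so is $Z^{\rm ws}$, because $\operatorname{Aut}(\mathbb C/\overline{\mathbb Q})$ permutes these subvarieties.

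**Proposition 5.1.** *If $x_0$ is algebraic and $Z$ is defined over $\overline{\mathbb Q}$, then $\Sigma(x_0)\cap Z\smallsetminus Z^{\rm ws}$ is finite.*

*Proof.* **Step 1: the fibres.** We use the structure theory of [P1]; see also [G1, §2]. Choose a Levi decomposition of $P$. Then $X=U_{\mathbb C}\times V_{\mathbb R}\times X_G$, and $P^u=U\times V$ has the group law
$$(\mathbf u,\mathbf v)(\mathbf u',\mathbf v')=(\mathbf u+\mathbf u'+\tfrac12\Psi(\mathbf v,\mathbf v'),\ \mathbf v+\mathbf v').$$

We may pass to a finite cover of $S$. So assume $\Gamma=(U_{\mathbb Z}\times V_{\mathbb Z})\rtimes\Gamma_G$, where $\Gamma_G$ is neat, $V_{\mathbb Z}$ is principally polarised, and $\Psi(V_{\mathbb Z},V_{\mathbb Z})\subset2U_{\mathbb Z}$.

Then $S\to\mathcal A\to S_G$ is a family as in Theorem B, with fibres
$$E_b=(U_{\mathbb Z}\times V_{\mathbb Z})\backslash(U_{\mathbb C}\times V_{\mathbb R}).$$
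The origin rigidifies the torsor, and $(\mathbf u,\mathbf v)\mapsto(\mathbf u,-\mathbf v)$ shows that it is symmetric.

Let $G_1$ be a group of Hodge type with the same adjoint datum as $G$. Shrinking $\Gamma_G$, we get from it a principally polarised abelian scheme $\mathcal A^1\to S_G$ with finite moduli map.

A *morphism* between torsors of the above form is a pair $(\lambda,f)$ of lattice maps compatible with $\Psi$, where $f$ is a homomorphism of abelian varieties. It corresponds to isomorphisms of rigidified line bundles. Hence it is algebraic, it is defined over any field of definition of $f$ and the rigidified torsors, and it transforms $\ell_v$ by $\lambda$. Write $[n]=(n^2,n)$.

We use Gao's Ax–Lindemann theorem [G1, Thm. 1.2], together with [PT, Lemma 4.1], in this form: a nonconstant real analytic semialgebraic arc in the preimage of $Z$ in $X$ maps into $Z^{\rm ws}$.

It implies that $\operatorname{Sp}(Z_b)\subset Z^{\rm ws}$. Indeed, a morphism from $\mathbb G_m$ to $E_b$ lifts to an affine map of universal covers. A morphism from an abelian variety lifts to a polynomial map, because a nowhere vanishing theta function is the exponential of a polynomial of degree at most two.

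**Step 2: finitely many isogeny classes.** Let $y_0$ be the pure part of $x_0$, with Mumford–Tate group $G_0$. By [RY1, Thm. 2.4], a pure generalised Hecke orbit is a finite union of geometric Hecke orbits. Apply this to the points $(y_0,\varphi y_0)$ of the product datum. It shows that the induced maps $\varphi:G_0\to G$ lie in finitely many $G(\overline{\mathbb Q})$-conjugacy classes.

Suppose $\varphi'=\operatorname{int}(\gamma)\varphi$. The two representations of $G_0$ on $V$ are isomorphic over $\overline{\mathbb Q}$, hence over $\mathbb Q$. So the two fibres of $\mathcal A$ are isogenous.

Let $y_1,y_1'$ be the corresponding points for $G_1$, on which $\gamma$ acts through the adjoint group. The map $\operatorname{int}(\gamma):\operatorname{MT}(y_1)\to G_1$ is rational and carries $y_1$ to $y_1'$. Both assertions hold after composing with the isogeny $G_1\to G_1^{\rm ad}\times G_1^{\rm ab}$, and this suffices by connectedness. So the two fibres of $\mathcal A^1$ are isogenous too.

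**Step 3: a normal form.** Choose a Levi decomposition of $M$. By conjugacy of Levi subgroups, each $\varphi:M\to P$ respects the Levi decompositions after conjugation by an element of $P^u(\mathbb Q)$. It then respects the weight gradings. Clearing denominators, we see that for each $x\in\Sigma(x_0)\cap E_b$, some $[n]x$ is the image of $s_0$ under a morphism from its fibre in $S_0$ to $E_b$.

Choose a multiple $p_0$ of $\pi s_0$ that generates a Zariski dense subgroup of an abelian subvariety $A_0$. Let $E_0\to A_0$ be the torsor given by
$$U_{\mathbb Z}=\operatorname{Hom}(\operatorname{NS}(A_0),\mathbb Z),\qquad\Psi(\mathbf v,\mathbf v')(\eta)=2\eta(\mathbf v,\mathbf v').$$
Every homomorphism $f$ from $A_0$ to the base of one of our torsors lifts uniquely to a morphism $\tilde f=(\lambda_f,f)$. The entries of $\lambda_f$ are quadratic in those of $f$.

Fix $\beta\in E_0(\overline{\mathbb Q})$ over $p_0$. Its image in the fibre of $s_0$ differs from some $[n]s_0$ by an element of the torus. Let $\Xi\subset\overline{\mathbb Q}^\times$ be the group generated by the coordinates of that element. Every $x\in\Sigma(x_0)\cap E_b$ then satisfies
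$$[n]x=\xi\cdot\tilde f(\beta)\quad\text{for some }n\ge1,\ \xi\in\Xi^t,\ f\in\operatorname{Hom}(A_0,A_b).\tag{7}$$

Let $\Sigma'\supset\Sigma(x_0)$ be the set of all algebraic $x$ that satisfy (7) and have $A_b,A_b^1$ in the isogeny classes of Step 2. It has finite rank.

Choose a number field $K$ over which all the fixed data are defined. These include $Z$, $Z^{\rm ws}$, $\beta$, $\Xi$, representatives $A_*$ of the isogeny classes, and all homomorphisms $A_0\to A_*$. Then $\Sigma'\cap Z\smallsetminus Z^{\rm ws}$ is Galois stable over $K$.

**Step 4: polynomial complexity.** Take the standard semialgebraic fundamental set $\mathcal F\subset X$, on which $\mathbf v$ and $\operatorname{Re}\mathbf u$ are bounded. The uniformisation restricted to $\mathcal F$ is definable in $\mathbb R_{\rm an,exp}$ [G1, §10].

The images of $\mathcal F$ in the Siegel spaces for $\mathcal A$ and $\mathcal A^1$ lie in finitely many integral translates of Siegel's fundamental domain. To see this, choose a definable lift of the moduli map, at neat level, to a finite union of such translates. On each cell where the lift is continuous, it differs from the period map by a single deck transformation.

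Describe a point of $X$ by $(\mathbf u,\mathbf v,J)$, where $J$ is the complex structure on $H_1(A_b^1,\mathbb R)$. Let $x\in\Sigma'\cap Z_b\smallsetminus Z^{\rm ws}$ have degree $\mathsf d$ over $K$. Call a quantity *small* if it is $O(\mathsf d^{O(1)})$. Call a rational number or matrix small if its numerators and denominators are.

*Claim.* The real coordinates of a lift of $x$ to $\mathcal F$ are small rational combinations of a fixed finite set of real numbers.

*The pure part.* We use the Masser–Wüstholz isogeny theorem and Orr's matrix bound [Or, §§3–5]. They give an isogeny $\psi:A_b\to A_*$ whose matrix in a Siegel-reduced basis is small. The same holds for $A_b^1$, which proves the claim for $J$.

The Faltings height changes by at most half the logarithm of the degree of an isogeny. Since the moduli map of $\mathcal A^1$ is finite, $h_{S_G}(b)$ is small. By Theorem B, $\hat h(x)$ is small, and hence so is the Néron–Tate height of $\psi\pi x$.

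*The abelian part.* Let $K'/K(x)$ be an extension of bounded degree over which all homomorphisms between $A_0,A_b,A_*$ are defined. Evaluation at $p_0$ embeds $\operatorname{Hom}(A_0,A_*)\otimes\mathbb Q$ in $A_*(K)\otimes\mathbb Q$, and sends $\psi f/n$ to $\psi\pi x$.

The trace shows that $[K':K]\psi\pi x$ lies in $A_*(K)$ modulo torsion. Its height is small, so $\psi f/n$, and hence $f/n$, is small. Torsion points of $A_*(K')$ have small order [Ma], and so do those of $A_b(K')$. Hence there are a small $n_1\ge1$ and a small integral $f_1=n_1f/n$ with $n_1\pi x=f_1(p_0)$.

*The toric part.* Write $[n_1]x=\xi_1\cdot\tilde f_1(\beta)$, with $\xi_1\in(K'^\times)^t$. Comparison with (7) gives $\xi_1^{n^2}=\xi^{n_1^2}$. The identity
$$\log|\xi_1|_v=n_1^2\ell_v(x)-\lambda_{f_1}\ell_v(\beta)$$
shows that $\xi_1$ has small logarithmic height.

Up to roots of unity in $K'$, which have small order, $\xi_1^{[K':K]}$ equals $N_{K'/K}\xi_1$. The coordinates of this norm lie in the intersection of $K^\times$ with the division group of $\Xi$, a finitely generated group. Therefore $\xi_1=\exp(2\pi i\alpha)$, where the coordinates of $\alpha$ are small rational combinations of fixed complex numbers.

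Fix a lift $(\mathbf u_\beta,\mathbf v_\beta)$ of $\beta$. For some $\gamma\in U_{\mathbb Z}\times V_{\mathbb Z}$,
$$(n_1^2\mathbf u,n_1\mathbf v)=\gamma\cdot(\alpha+\lambda_{f_1}\mathbf u_\beta,\ f_1\mathbf v_\beta).$$
Since $\mathbf v$ and $\operatorname{Re}\mathbf u$ are bounded, $\gamma$ is small. This proves the claim.

**Step 5: counting.** By the claim, there is a fixed real linear map $\Phi$ such that the lifts of the $\mathsf d$ conjugates of $x$ are images of small rational points. These points lie in the definable set of parameters that $\Phi$ sends to points of $\mathcal F$ above $Z\smallsetminus Z^{\rm ws}$.

By the block form of the Pila–Wilkie theorem [Pa, Thm. 3.6], they lie in $O(\mathsf d^{1/2})$ connected, locally semialgebraic blocks contained in this set. By Ax–Lindemann, $\Phi$ is constant on each block. Hence $\mathsf d\ll\mathsf d^{1/2}$. So $\mathsf d$ is bounded, and the claim leaves finitely many possibilities for $x$. ∎

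## 6. Proof of Theorem A

We may assume that all levels are neat. Shimura morphisms map $\Sigma(x_0)$ into $\Sigma(x_0)$. For a morphism induced by a subdatum, the preimage of $\Sigma(x_0)$ is $\Sigma(x_0)$, because $\operatorname{MT}(\varphi\circ x_0)=\varphi(M)$.

Write $\langle Y\rangle$ for the weakly special closure of an irreducible $Y$, and put $\delta_{\rm ws}(Y)=\dim\langle Y\rangle-\dim Y$. Call a positive-dimensional irreducible closed $Y\subset Z$ *atypical* if $\delta_{\rm ws}(Y)<\delta_{\rm ws}(Z)$.

We apply the geometric mixed Zilber–Pink theorem of Baldi and Urbanik [BU, Thm. 7.1] to the smooth locus of $Z$. It gives finitely many diagrams
$$S\xleftarrow{\ \iota\ }S'\xrightarrow{\ \rho\ }S'',\tag{8}$$
with $\iota$ finite and induced by a subdatum, and $\rho$ induced by a quotient. For every maximal atypical $Y$ meeting the smooth locus, $\langle Y\rangle$ is the image under $\iota$ of a component of a fibre of $\rho$, in one of these diagrams.

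The next lemma is our form of the argument of [AD, §4].

**Lemma 6.1.** *Suppose a collection of atypical subvarieties has Zariski dense union in $Z$. Then there are a diagram (8) and an irreducible closed $Z'\subset S'$ with $\iota(Z')=Z$, such that:*

1. *the subvarieties of $Z'$ that map onto members of the collection, and that $\rho$ maps to points, have dense union in $Z'$;*
2. *$Z''=\overline{\rho(Z')}$ is not weakly special.*

*Proof.* Discard the members contained in the singular locus. Enlarge each remaining member $Y$ to a maximal atypical $Y^+$. Lift $Y^+$ to a fibre of $\rho$ in one of the diagrams, and lift $Y$ inside it.

Pass to a subcollection, still with dense union, for which the diagram, $\dim Y^+$, and a component $Z'$ of $\iota^{-1}(Z)$ containing the lift of $Y^+$ are fixed. Since $\iota$ is finite, this gives (1).

By semicontinuity of fibre dimension, $\dim Z''\le\dim Z-\dim Y^+$. The fibres of $\rho$ have dimension $\dim\langle Y^+\rangle$. If $Z''$ were weakly special, the components of $\rho^{-1}(Z'')$ would be too, and so
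$$\dim\langle Z\rangle\le\dim Z''+\dim\langle Y^+\rangle\le\dim Z+\delta_{\rm ws}(Y^+).$$
This contradicts the atypicality of $Y^+$. ∎

**The case of algebraic $x_0$.** We use induction on $\dim Z$, for all $S$ at once. As the closure of a set of algebraic points, $Z$ is defined over $\overline{\mathbb Q}$.

Suppose $Z$ is not weakly special. Then $\dim Z>0$ and $\delta_{\rm ws}(Z)>0$. Proposition 5.1 gives $Z^{\rm ws}=Z$, so Lemma 6.1 applies to the positive-dimensional weakly special subvarieties of $Z$.

The resulting $Z''$ has smaller dimension than $Z$, and $\Sigma(x_0)$ is dense in it. By induction it is weakly special, contradicting the lemma.

**The general case.** Reductions of this kind for the Zilber–Pink conjecture are due to Barroero and Dill [BD].

Let $T\subset S_0$ be the $\overline{\mathbb Q}$-Zariski closure of $s_0$. We may assume $\dim T>0$. Let $\mathcal Z\subset S_0\times S$ be the $\overline{\mathbb Q}$-Zariski closure of $\{s_0\}\times Z$. The points of $\Sigma(x_0)$, and hence $Z$, are defined over the algebraic closure of $\overline{\mathbb Q}(s_0)$. Therefore
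$$\dim\mathcal Z=\dim T+\dim Z.$$

For $p=[\varphi\circ x_0]\in Z$, let $T_p$ be the $\overline{\mathbb Q}$-Zariski closure of $(s_0,p)$. The $T_p$ have dense union in $\mathcal Z$. Each lies in the special subvariety defined by the graph of $\varphi$, which is finite over $S_0$. Hence $T_p\to T$ is finite and surjective, and $\delta_{\rm ws}(T_p)\le\delta_{\rm ws}(T)$.

Fix $[x_1]\in T(\overline{\mathbb Q})$. A point of $T_p$ above it has the form $[(\gamma x_1,\varphi\circ\gamma x_1)]$ with $\gamma\in M(\mathbb Q)$. So every $T_p$ meets the single algebraic orbit $\Sigma(x_1)\subset S_0\times S$.

Suppose $\delta_{\rm ws}(\mathcal Z)>\delta_{\rm ws}(T)$. Then the $T_p$ are atypical in $\mathcal Z$. In Lemma 6.1, their lifts are contracted to points of $\Sigma(x_1)$, and these points are dense in $Z''$. By the algebraic case $Z''$ is weakly special, contradicting the lemma.

Thus $\delta_{\rm ws}(\mathcal Z)\le\delta_{\rm ws}(T)$, that is,
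$$\dim\langle\mathcal Z\rangle\le\dim\langle T\rangle+\dim Z.$$

The image of $\langle\mathcal Z\rangle$ in $S_0$ is weakly special and contains $T$. By homogeneity, the fibres of $\langle\mathcal Z\rangle$ over this image are equidimensional, and their components are weakly special. By the last inequality, they have dimension at most $\dim Z$.

The fibre over $s_0$ contains $\{s_0\}\times Z$, which is therefore one of its components. So $Z$ is weakly special. ∎
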